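# Braid group representations and universality of anyons

Claude

*Autonomous unpublished manuscript*

**Abstract.** Each object of a unitary braided fusion category gives rise to unitary representations of the braid groups. We prove that if the square of the dimension of a simple object is not an integer, then creating, braiding and annihilating pairs of this object is universal for quantum computation: approximating the corresponding link invariant is BQP-complete. This had been conjectured in general and was known for special families. The same conclusion holds for the Reshetikhin–Turaev invariants of Heegaard splittings, for every unitary modular category which is not weakly integral.

**Contents.** 1 Introduction · 2 Braid group action on state spaces · 3 Channels and auxiliary pairs · 4 The Lie algebra of the braid action · 5 Main theorem · A Finite images and weak integrality

## 1 Introduction

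Let $\mathcal C$ be a unitary braided fusion category, and let $x\in\mathcal C$ be a simple object of dimension $d_x$. Such an object models a type of anyon. In the basic experiment one creates $n$ pairs $x\otimes x^*$ from the vacuum, moves the $2n$ particles along a pure braid $b$, and tests whether all pairs annihilate again. The amplitude for this is
$$\mathsf A_x(b)=d_x^{-n}\,Z_x(\hat b),$$
where $\hat b$ is the plat closure of $b$ and $Z_x$ is the link invariant defined by $x$.

Write $\mathrm{Amp}(x)$ for the following promise problem: given $n$ and a word for $b$, decide whether $|\mathsf A_x(b)|\ge\frac23$ or $|\mathsf A_x(b)|\le\frac13$. A quantum computer can solve it in polynomial time. We call $x$ *universal* if conversely every problem in BQP reduces to it.

We will prove the following (Theorem 5.1 is slightly more general).

**Theorem 1.1.** Let $x$ be a simple object in a unitary braided fusion category. If $d_x^2\notin\mathbb Z$, then $\mathrm{Amp}(x)$ is BQP-complete.

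If $\mathcal C$ is modular, it also defines invariants $Z_{\mathcal C}(M)$ of closed 3-manifolds. We normalise them by $|Z_{\mathcal C}(S^3)|=D^{-1}$, where $D^2=\dim\mathcal C$. For a mapping class $\phi$ in genus $g$, let $M_\phi$ be the manifold obtained by gluing two copies of a handlebody along $\phi$.

**Corollary 1.2.** Let $\mathcal C$ be a unitary modular category with $\dim\mathcal C\notin\mathbb Z$. Given $g$ and a word $\phi$ in the Lickorish generators, it is BQP-complete to decide whether $D^{1-g}|Z_{\mathcal C}(M_\phi)|$ is at least $\frac23$ or at most $\frac13$.

The expectation that every anyon with $d_x^2\notin\mathbb Z$ is universal goes back to Rowell and to Naidu and Rowell, see [Ro, NR] and the survey [RW]. To our knowledge, all previous proofs of universality treat particular families.

- Freedman, Larsen and Wang settled the Jones representations and their analogues of type $A$ [FLW1, FLW2], see also [AA, Ku].
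- Representations of BMW type are treated in [LRW].
- The recent paper [Ha] gives a criterion for certain self-dual objects with multiplicity-free fusion rules, and applies it to the centre of the Haagerup category.
- Turaev–Viro invariants of Heegaard splittings are treated for particular quantum groups in [AJKR].

These works rest on the density of the image in a unitary group. Our proof does not identify the closure of the image, and it needs no information on fusion rules or braiding eigenvalues.

**Remark 1.3.**

1. Universality is often phrased as density of the image in the projective unitary group of each irreducible constituent. In that form the statement is false in general. If $\tau$ is the Fibonacci anyon, then for $x=\tau\boxtimes\tau$ the braid group acts diagonally on tensor squares. Theorem 1.1 is the computational statement, and it covers such examples. As to the closure of the image, we show that its dimension grows exponentially with the number of strands (Corollary 5.2).

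2. The hypothesis cannot simply be omitted, since the Ising anyon has $d_x^2=2$ and can be simulated classically. The property F conjecture [NR] predicts finite braid images whenever $d_x^2\in\mathbb Z$. This is known for weakly group-theoretical categories [GN]. We prove nothing about that case.

The strategy has some resemblance to that of Romaidis and Runkel [RR]. They study a subspace of $\mathrm{End}(V)=V\otimes V^*$ which is stable under the mapping class group, namely the space of invariants, and they do so for all genera at once. Additional handles carrying dual pairs of labels yield relations, which they evaluate summand by summand until only scalars attached to fusion channels remain. The labels accessible in this way form the adjoint subcategory.

We study another stable subspace of $\mathrm{End}(V)$, the Lie algebra of the closure of the image. Auxiliary pairs take the place of handles, and in Corollary 1.2 they are handles. They allow us to separate the fusion channels of a Lie algebra element and to turn each channel into a Wilson loop (Section 3). These channels lie in the adjoint subcategory, and the hypothesis forces one of them to have non-integer dimension (Section 4). The resulting Wilson loops do not commute, and from them we build qubits and gates (Section 5).

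Three ideas are borrowed. Dragging a point around a curve to obtain a loop operator appears in [KS]. Averaging over many auxiliary strands appears in [GK]. Using a fresh auxiliary state for each short time step appears in [LMR].

### Conventions

Categories carry their positive spherical structure and are taken to be strict. We often write $UV$ for $U\otimes V$, and we write $\dagger$ for the adjoint and $\mathrm{Irr}(\mathcal C)$ for the set of simple objects. The normalised trace on $\mathrm{End}(U)$ is $\tau$. The monodromy is $m_{U,V}=c_{V,U}c_{U,V}$, and we set $s(U,V)=\tau(m_{U,V})$. By unitarity, $s(U,V)=1$ if and only if $m_{U,V}=\mathrm{id}$.

The fusion subcategory generated by $U$ is $\langle U\rangle$, and $\mathcal K'$ is the centraliser of $\mathcal K$. Objects of $\mathcal C'$ are called *transparent*. The category $\mathcal C$ is *weakly integral* if $\dim\mathcal C\in\mathbb Z$. BQP stands for the class of promise problems, and reductions are deterministic, polynomial-time and many-one.

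## 2 Braid group action on state spaces

This section collects the known facts that we use and fixes notation for the representations.

**(F1)** For simple $c$, the number $d_c$ is an algebraic integer whose conjugates have absolute value at most $d_c$ [ENO, Sec. 8]. Hence the summands of an object of integer dimension have integer dimension. Likewise, if $\dim\mathcal C$ is rational, then $d_c^2\in\mathbb Z$ for all simple $c$.

**(F2)** Transparent objects have integer dimension. For a fusion subcategory $\mathcal K$ one has $\dim\mathcal K\cdot\dim\mathcal K'=\dim\mathcal C\cdot\dim(\mathcal K\cap\mathcal C')$ [DGNO, Thm. 3.10].

**(F3)** Every monodromy $m_{U,V}$ has finite order [Et].

**(F4)** Call $\mathcal C$ *reduced* if its only transparent simple objects are $\mathbb 1$ and possibly one invertible object $\psi$ with twist $-1$. Every $\mathcal C$ admits a unitary braided tensor functor $F:\mathcal C\to\mathcal C_0$ to a reduced category, such that each simple object of $\mathcal C_0$ is a summand of some $F(U)$ and $\dim\mathcal C/\dim\mathcal C_0\in\mathbb Z$. This is de-equivariantisation by the maximal Tannakian subcategory of $\mathcal C'$, see [Mü1] and [DGNO, Sec. 4].

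In a reduced category $\psi z\not\cong z$ for simple $z$, because the twists differ. Therefore $\mathbb 1$ is the only transparent summand of $zz^*$.

A *colour* is a formal sum $\omega=\sum_i\lambda_i\,i$ of distinct simple objects with positive algebraic coefficients. We put
$$X=\bigoplus_i i,\qquad d_\omega=\sum_i\lambda_id_i,\qquad \pi_i=\frac{\lambda_id_i}{d_\omega},\qquad \eta=\sum_i\sqrt{\pi_i/d_i}\ \mathrm{coev}_i:\ \mathbb 1\to XX^* .$$
Then $\eta$ is a unit vector. For a pure braid $b$ on $2n$ strands define
$$\mathsf A_\omega(b)=(\eta^{\otimes n})^\dagger\,b\,\eta^{\otimes n}=d_\omega^{-n}Z_\omega(\hat b),\tag{2.1}$$
where $Z_\omega$ is extended multilinearly in the colours of the components. The problem $\mathrm{Amp}(\omega)$ is defined as in the introduction.

A *word* is a tensor product $w$ of copies of $X$ and $X^*$, each copy being one strand. Let $\Gamma(w)\subset\mathrm{End}(w)$ be the image of the pure braid group, $G(w)$ its closure, and $\mathfrak g(w)$ the Lie algebra of $G(w)$. We use the same notation when the strands are labelled by other objects. Elements of $\mathfrak g(w)$ are anti-Hermitian. By naturality they commute with endomorphisms of the individual strands, so they preserve each colouring of the strands by summands of $X$ and $X^*$.

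We may assume that the associator and braiding have algebraic entries in orthonormal bases. Indeed, the unitary solutions of the pentagon and hexagon equations form a real algebraic set over $\mathbb Q$. Each of its components contains an algebraic point, and by Ocneanu rigidity [ENO] all points of a component give equivalent categories. The compact group $G(w)$ is then the real Zariski closure of a set of algebraic points, so $\mathfrak g(w)$ is spanned by algebraic matrices. All choices below are made with algebraic entries.

**Lemma 2.1.** $\mathrm{Amp}(\omega)$ lies in BQP.

*Proof.* This is the standard simulation [FKW]. Record a fusion tree basis vector of $\mathcal C(\mathbb 1,w)$ by its sequence of labels and multiplicity indices. A crossing is then a unitary on boundedly many adjacent registers, and $\eta^{\otimes n}$ is a product state. Preparing this state, applying $b$ and testing for it succeeds with probability $|\mathsf A_\omega(b)|^2$. ∎

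## 3 Channels and auxiliary pairs

In this section $\mathcal C$ is reduced and generated by $X$. We describe the operators that can be obtained from $\mathfrak g$ by adding pairs in the state $\eta$ and annihilating them again.

For objects $U_1,U_2$, semisimplicity and duality give an isomorphism
$$\bigoplus_{z\in\mathrm{Irr}(\mathcal C)}\mathcal C(U_1,U_1z)\otimes\mathcal C(zU_2,U_2)\ \xrightarrow{\ \cong\ }\ \mathrm{End}(U_1U_2),\qquad f\otimes g\mapsto(\mathrm{id}\otimes g)(f\otimes\mathrm{id}).\tag{3.1}$$
We write $h=\sum_zh_z$ accordingly, and call $z$ a *channel* of $h$ across the cut $U_1|U_2$ if $h_z\ne0$. In a string diagram, $h_z$ is a horizontal $z$-line joining the two sides. The decomposition is compatible with composition by morphisms on either side of the cut, and
$$(h_z)^\dagger=(h^\dagger)_{z^*},\qquad \tau\big((h_z)^\dagger h'_{y}\big)=0\quad\text{for }y\not\cong z.\tag{3.2}$$

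The *Wilson loop* $W_z(V)\in\mathrm{End}(V)$ is the normalised partial trace of $m_{V,z}^{-1}$ over $z$. It acts on a simple summand $c$ of $V$ by $\overline{s(c,z)}$. For simple $z$, the component of $m_{V,z}^{-1}$ in the channel $\mathbb 1$ is $W_z(V)\otimes\mathrm{id}_z$.

For a fusion subcategory $\mathcal K$, let $\Pi_{\mathcal K}(V)$ be the projection onto the summands of $V$ that lie in $\mathcal K$. Only finitely many numbers $s(c,z)$ occur. Hence there is a real polynomial $f_0$ such that
$$f_0(W_z(V))=\Pi_{\langle z\rangle'}(V)\qquad\text{for all simple }z\text{ and all }V.\tag{3.3}$$

**Definition 3.1.** For $h\in\mathrm{End}(w(XX^*)^l)$ put
$$\mathsf C_l(h)=(\mathrm{id}\otimes\eta^{\otimes l})^\dagger\,h\,(\mathrm{id}\otimes\eta^{\otimes l})\ \in\mathrm{End}(w).$$
Let $\mathfrak L(w)$ be the set of all $\mathsf C_l(h)$ with $l\ge0$ and $h\in\mathfrak g(w(XX^*)^l)$. Define $\mathfrak L'(w)$ in the same way with $[\mathfrak g,\mathfrak g]$ in place of $\mathfrak g$.

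The map $\mathsf T:\mathrm{End}(wX)\to\mathrm{End}(w)$, $\mathsf T(h)=\mathsf C_1(h\otimes\mathrm{id}_{X^*})$, closes the last strand. It is the sum over $i$ of $\pi_i$ times the normalised partial trace of the $i$-th diagonal block.

Let $h$ use $l$ auxiliary pairs and let $h'$ use $l'$. Write $h_{(1)}$ and $h'_{(2)}$ for the same operators acting on $w$ and on the first $l$, respectively the last $l'$, of $l+l'$ pairs. For $h'_{(2)}$ this involves conjugating by the braiding of the two groups of pairs. Since $\eta$ slides through crossings,
$$\mathsf C_{l+l'}(h_{(1)}h'_{(2)})=\mathsf C_l(h)\,\mathsf C_{l'}(h'),\qquad \mathsf C_{l+l'}(h'_{(2)}h_{(1)})=\mathsf C_{l'}(h')\,\mathsf C_l(h).\tag{3.4}$$

**Lemma 3.2.**

1. $\mathfrak L'(w)\subset\mathfrak L(w)$ are real vector spaces, and $[\mathfrak L(w),\mathfrak L(w)]\subset\mathfrak L'(w)$.
2. Both families are preserved by conjugation with braids, by adding idle strands, and by $\mathsf T$.

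*Proof.* The families $\mathfrak g$ and $[\mathfrak g,\mathfrak g]$ are preserved by adding idle strands. They are preserved by conjugation with braids because the pure braid group is normal. Sliding the auxiliary pairs through crossings transfers both properties to $\mathfrak L$ and $\mathfrak L'$. The statement for $\mathsf T$ then follows from $\mathsf C_1\circ\mathsf C_l=\mathsf C_{l+1}$.

Adding idle pairs does not change $\mathsf C_l(h)$, so any two elements can be written with the same $l$ and then added. Finally, (3.4) gives $[\mathsf C_l(h),\mathsf C_{l'}(h')]=\mathsf C_{l+l'}([h_{(1)},h'_{(2)}])$. ∎

**Lemma 3.3.** Let $w,U$ be words and $H\in\mathfrak L(wU)$. The sum of the components of $H$ in transparent channels across $w|U$ lies in $\mathfrak L(wU)$.

*Proof.* By Lemma 3.2, the map
$$\Phi(H)=\mathsf T\big(m_{U,X}\,(H\otimes\mathrm{id}_X)\,m_{U,X}^{-1}\big)$$
preserves $\mathfrak L(wU)$. In the diagram for $\Phi(H_y)$, the closed $X$-strand can be pulled off $U$ and is left encircling the $y$-line. Hence $\Phi(H_y)=\mu_yH_y$ with $\mu_y=\sum_i\pi_i\,s(y,i)$.

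The $\pi_i$ are positive with sum $1$, and $|s(y,i)|\le1$. So $\mu_y=1$ exactly when $y$ centralises $X$, that is, when $y$ is transparent. Apply to $\Phi$ a real polynomial which is $1$ at $1$ and vanishes at all other $\mu_y$. ∎

The next proposition is the central step. It converts the channels of a Lie algebra element into operators on strands which that element did not touch.

**Proposition 3.4.** Let $U=U_1U_2$ be a word and $a\in\mathfrak g(U)$. Decompose $a$ across $U_1|U_2$ and put
$$a_{\mathcal K}=\sum_{z:\ \langle z\rangle'=\mathcal K}a_z .$$
Let $V_1,\dots,V_t$ be words and $S\subset\{1,\dots,t\}$. Let $\Pi^S_{\mathcal K}$ act as $\Pi_{\mathcal K}(V_j)$ on $V_j$ for $j\in S$, and as the identity on the other $V_j$. Then
$$\sum_{\mathcal K}\Pi^S_{\mathcal K}\otimes a_{\mathcal K}\ \in\ \mathfrak L(V_1\cdots V_t\,U).$$
The number of auxiliary pairs needed is at most a constant times $|S|$.

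*Proof.* By (3.3) and linearity, it suffices to show that
$$H=\sum_zB_z\otimes a_z,\qquad B_z=\bigotimes_jW_z(V_j)^{n_j},$$
lies in $\mathfrak L$ for all $n_j\ge0$. This is clear when all $n_j$ vanish. We assume it for $H$ and raise one exponent by $1$. After permuting the blocks $V_j$ by a braid, we may assume that it is the exponent of the last block $V=V_t$.

Conjugate $H$ by $m_{V,U_1}$, which commutes with $B_z\otimes\mathrm{id}$. For $f:U_1\to U_1z$, naturality and the hexagon identities give
$$(m_{V,U_1}\otimes\mathrm{id}_z)(\mathrm{id}_V\otimes f)\,m_{V,U_1}^{-1}=(c_{U_1,V}\otimes\mathrm{id}_z)(\mathrm{id}_{U_1}\otimes m_{V,z}^{-1})(c_{U_1,V}^{-1}\otimes\mathrm{id}_z)(\mathrm{id}_V\otimes f).$$
Thus the $z$-line of $a_z$ now makes a detour around $V$.

Decompose $m_{V,z}^{-1}$ across $V|z$. Its component in a channel $y$ contributes to the conjugate of $H$ only in the channel $y$ across $V_1\cdots V_t|U$. Every such $y$ is a summand of $zz^*$, so the only transparent one is $\mathbb 1$. That component is $W_z(V)\otimes\mathrm{id}_z$. Lemma 3.3 therefore gives $\sum_zB_zW_z(V)\otimes a_z\in\mathfrak L$.

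Each such step uses a bounded number of pairs, and at most $|S|\deg f_0$ steps are needed. Taking linear combinations requires no further pairs. ∎

## 4 The Lie algebra of the braid action

We keep the assumptions of Section 3. Proposition 3.4 is useful only if $\mathfrak g$ has a suitable channel, and this is where the dimension enters. Since elements of $\mathfrak g$ preserve colourings, their channels lie in the adjoint subcategory, which is generated by the objects $cc^*$ with $c$ simple.

**Proposition 4.1.** Suppose that $\mathcal C$ is not weakly integral. Then there are $k,l\ge1$ and $a\in\mathfrak g(X^kX^l)$ which has a channel $z$ across $X^k|X^l$ with $d_z\notin\mathbb Z$.

*Proof.* Let $\mathcal Z$ be generated by all channels of all such elements, and suppose that these channels have integer dimension. By (F1), $\dim\mathcal Z\in\mathbb Z$. By (F2), $\mathcal N=\mathcal Z'$ is not weakly integral. We show that $\Gamma(y_1\cdots y_n)$ is finite for all simple $y_j\in\mathcal N$, which contradicts Lemma A.1.

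Choose isometries $y_j\to X^{k_j}$. By cabling, $G(y_1\cdots y_n)$ is a quotient of a closed subgroup of $G(X^{k_1+\dots+k_n})$. Hence each $h\in\mathfrak g(y_1\cdots y_n)$ is the restriction of an element of $\mathfrak g(X^{k_1+\dots+k_n})$. It follows that the channels of $h$ across every cut lie in $\mathcal Z$, so they centralise all the $y_j$.

Put $V=y_3\cdots y_n$ and apply (3.1) twice. This writes $h$ as a sum of composites of morphisms
$$f_1:y_1\to y_1e,\qquad f_2:ey_2\to y_2e',\qquad g:e'V\to V,$$
with $e,e'\in\mathcal Z$. As $e$ and $e'$ centralise $y_1$ and $y_2$, we have
$$m_{y_1e,y_2}=m_{y_1,ey_2},\qquad m_{y_1,y_2e'}=m_{y_1,y_2}\otimes\mathrm{id}_{e'}.$$
By naturality, $h$ commutes with $m_{y_1,y_2}\otimes\mathrm{id}_V$.

This holds for every ordering of the $y_j$, and the pure braid group is generated by conjugates of the monodromy of the first two strands. So $\Gamma=\Gamma(y_1\cdots y_n)$ centralises the identity component of its closure. The centre of $\Gamma$ therefore has finite index, and $[\Gamma,\Gamma]$ is finite by Schur's theorem. By (F3), $\Gamma$ is generated by finitely many elements of finite order. So its abelianisation is finite, and hence so is $\Gamma$. ∎

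For $v=X^k$ let $\eta_v:\mathbb 1\to vv^*$ consist of $k$ nested copies of $\eta$. It is obtained from $\eta^{\otimes k}$ by applying a braid. On the word $u=vv^*vv^*$ consider
$$\xi=\eta_v\otimes\eta_v,\qquad p_{\mathcal K}=\Pi_{\mathcal K}(vv^*)\otimes\mathrm{id}_{vv^*},\qquad q_{\mathcal K}=\mathrm{id}_v\otimes\Pi_{\mathcal K}(v^*v)\otimes\mathrm{id}_{v^*}.\tag{4.1}$$
Note that $p_{\mathcal K}\xi=\xi$ for every $\mathcal K$.

**Lemma 4.2.** If $z$ is a simple summand of $v$ with $d_z\notin\mathbb Z$ and $\mathcal K=\langle z\rangle'$, then $[p_{\mathcal K},q_{\mathcal K}]\,\xi\ne0$.

*Proof.* Choose a copy of $z$ inside one colouring of $v$, and project the four factors of $u$ onto $z,z^*,z,z^*$. This projection commutes with $p_{\mathcal K}$ and $q_{\mathcal K}$, and it maps $\xi$ to a non-zero multiple of $\mathrm{coev}_z\otimes\mathrm{coev}_z$. So we may replace $v$ by $z$ and work in $\langle z\rangle$.

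Apply the functor $F$ of (F4) for the category $\langle z\rangle$. The operator $\Pi_{\mathcal K}$ is the spectral projection of $W_z$ for the eigenvalue $1$. Since $F(z)$ generates the target category, $F(\Pi_{\mathcal K})$ is the projection onto the transparent summands.

As $d_z\notin\mathbb Z$, the object $F(z)$ has a simple summand $z_0$ of dimension $d_0>1$. Project onto $z_0$ as before. The only transparent summand of $z_0z_0^*$ and of $z_0^*z_0$ is $\mathbb 1$, so $p_{\mathcal K}$ and $q_{\mathcal K}$ become the Jones projections $e_1$ and $e_2$. For the normalised vector $\zeta$ proportional to $\mathrm{coev}_{z_0}\otimes\mathrm{coev}_{z_0}$ we have $\|e_1e_2\zeta\|=d_0^{-2}$ and $\|e_2e_1\zeta\|=d_0^{-1}$. These are different. ∎

## 5 Main theorem

**Theorem 5.1.** Let $\omega$ be a colour in a unitary braided fusion category, and suppose that $\langle X\rangle$ is not weakly integral. Then $\mathrm{Amp}(\omega)$ is BQP-complete.

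By (F1), Theorem 1.1 is the case $\omega=x$. We first derive Corollary 1.2.

*Proof of Corollary 1.2.* The state space in genus $g$ is
$$V_g=\bigoplus_{i_1,\dots,i_g}\mathcal C(\mathbb 1,\,i_1i_1^*\cdots i_gi_g^*).$$
If $v_0$ is the unit vector of the empty handlebody, then $D^{1-g}|Z_{\mathcal C}(M_\phi)|=|\langle v_0,\phi v_0\rangle|$ [Tu, Ch. IV]. The generators act locally in a fusion tree basis (see [RR, Sec. 2]), so the problem lies in BQP as in Lemma 2.1.

Cutting the surface along its $g$ meridians gives a sphere with $2g$ holes. Pure braids on $2g$ strands act on $V_g$ through mapping classes of this sphere. Let $S$ be the product of the $S$-transformations of all handles. Up to a phase, $Sv_0$ is the tensor product of $g$ copies of $\sum_i(d_i/D)\,|i\rangle$, where $|i\rangle$ is the normalised coevaluation. Hence
$$|\langle v_0,S^{-1}b\,S\,v_0\rangle|=|\mathsf A_\omega(b)|\qquad\text{for }\omega=\sum_{i\in\mathrm{Irr}(\mathcal C)}d_i\,i .$$

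A pure braid word can be rewritten in the standard generators of the pure braid group in polynomial time, using permutation braids as coset representatives. Each standard generator is conjugate, by at most $g$ exchanges of neighbouring handles, to a braid supported on two neighbouring handles. It is therefore a word of length $O(g)$ in the Lickorish generators. Now apply Theorem 5.1. ∎

To prove Theorem 5.1, replace the category by $\langle X\rangle$ and apply the functor $F$ of (F4). The colour $F(\omega)$ has the same link invariants as $\omega$, and the dimension of the category stays irrational. **From now on, $\mathcal C$ is therefore reduced, generated by $X$, and not weakly integral.**

We fix $U=X^kX^l$, $a$ and $z$ as in Proposition 4.1. We also fix a power $v$ of $X$ containing $z$, and use the notation (4.1). Let $\mathbb K$ be the finite set of subcategories $\mathcal K$ with $a_{\mathcal K}\ne0$. It contains $\langle z\rangle'$.

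The results so far already bound the size of the image from below.

**Corollary 5.2.** Let $x$ be as in Theorem 1.1. There is $C>0$ such that $\dim G(x^{\otimes n})\ge2^{n/C}$ for all large $n$.

*Proof.* Take $\omega=x$, reduce as above, and apply Proposition 3.4 with $V_1=\dots=V_t=vv^*$. By Lemma 4.2, $\Pi_{\langle z\rangle'}(vv^*)$ is not a scalar. The $a_{\mathcal K}$ with $\mathcal K\in\mathbb K$ are linearly independent. So the $2^t$ subsets $S$ give linearly independent elements, and $\dim\mathfrak g(w)\ge2^t$ for a word $w$ of length $O(t)$.

Since $F$ is faithful, the same bound holds for the corresponding word in $x$ and $x^*$. Finally, $x^*$ is a summand of a power of $x$, so the claim follows by cabling. ∎

The rest of the proof of Theorem 5.1 is organised as follows.

1. In Section 5.1 we eliminate the factors $a_{\mathcal K}$ from Proposition 3.4. What remains is a sum over $\mathbb K$, and we select one term with the help of a reference system.
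2. In Section 5.2 we obtain arbitrary real gates on cells, each of which carries a qubit only with a certain probability.
3. In Section 5.3 we simulate a circuit on such cells and approximate the gates by braids.

### 5.1 Separating the channels

By (3.2) each $a_{\mathcal K}$ is anti-Hermitian, because $\langle y\rangle=\langle y^*\rangle$. It also preserves colourings. Closing all strands of $U$ by $\mathsf T$ gives a positive combination of the traces on the individual colourings. So (3.2) implies, for $\mathcal K,\mathcal M\in\mathbb K$,
$$\mathsf T^{k+l}(a_{\mathcal K}a_{\mathcal M})=-\gamma_{\mathcal K}\,\delta_{\mathcal K,\mathcal M}\qquad\text{with }\gamma_{\mathcal K}>0.\tag{5.1}$$

Call a family $B=(B_{\mathcal K})_{\mathcal K\in\mathbb K}$ of Hermitian endomorphisms of a word $w$ *admissible* if $\sum_{\mathcal K}B_{\mathcal K}\otimes a_{\mathcal K}\in\mathfrak L(wU)$. Admissible families form a real vector space. It contains the families $\Pi^S$ of Proposition 3.4.

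**Lemma 5.3.** Let $B,B'$ be admissible and let $H\in\mathfrak L(w)$. Then:

1. the family $([H,B_{\mathcal K}])_{\mathcal K}$ is admissible;
2. $\sum_{\mathcal K}\gamma_{\mathcal K}[B_{\mathcal K},B'_{\mathcal K}]\in\mathfrak L'(w)$.

*Proof.* For part 1, take the bracket with $H\otimes\mathrm{id}_U$. For part 2, take the bracket of the two elements of $\mathfrak L(wU)$, close the strands of $U$, and use (5.1). Lemma 3.2 justifies both steps. ∎

The *reference system* is a word $w_0=v_1v_1^*\cdots v_Rv_R^*$ in the state $\Psi_0=\eta_{v_1}\otimes\dots\otimes\eta_{v_R}$, where the $v_j$ are powers of $X$. For $\mathbf c=(c_1,\dots,c_R)$, let $E_{\mathbf c}$ project each $v_j$ onto its $c_j$-isotypic part.

The numbers $\|E_{\mathbf c}\Psi_0\|^2$ make the $c_j$ independent random variables, and each simple summand of $v_j$ occurs with positive probability. Call $\mathbf c$ *complete* if every simple object of $\mathcal C$ occurs among the $c_j$. We fix $R$ and the $v_j$ so that $\mathbf c$ is complete with probability at least $\frac{59}{60}$.

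Given $\mathbf c$, the *pattern* of $\mathcal K$ is the element $\beta\in\{0,1\}^R$ with $\beta_j=1$ if and only if $c_j\in\mathcal K$. For $\beta\in\{0,1\}^R$ put
$$\chi^\beta_{\mathcal K}=\prod_{\beta_j=1}\Pi_{\mathcal K}(v_j)\prod_{\beta_j=0}\big(1-\Pi_{\mathcal K}(v_j)\big)\ \in\mathrm{End}(w_0).$$
On the range of $E_{\mathbf c}$, this operator is $1$ if $\beta$ is the pattern of $\mathcal K$ and $0$ otherwise. If $\mathbf c$ is complete, distinct subcategories have distinct patterns. In that case $\chi^\beta_{\mathcal K}E_{\mathbf c}\ne0$ for at most one $\mathcal K$.

### 5.2 Qubits and gates

A *cell* is a copy of the word $u$, initially in the state $\xi$. For $\mathcal K\in\mathbb K$ put
$$A_{\mathcal K}=\gamma_{\mathcal K}[p_{\mathcal K},q_{\mathcal K}].$$
This operator is anti-Hermitian. It anticommutes with $2p_{\mathcal K}-1$ and with $2q_{\mathcal K}-1$.

Choose an odd real polynomial $f_1$ with $f_1(\mathrm i\nu)=\mathrm i$ whenever $\nu>0$ and $\mathrm i\nu$ is an eigenvalue of some $A_{\mathcal K}$. Put $J_{\mathcal K}=f_1(A_{\mathcal K})$. Then $J_{\mathcal K}$ is anti-Hermitian and anticommutes with $2p_{\mathcal K}-1$, and $-J_{\mathcal K}^2$ is the support projection of $A_{\mathcal K}$.

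Suppressing the index $\mathcal K$, define
$$\xi_0=-J^2\xi,\qquad \xi_1=J\xi,\qquad \xi_\perp=\xi-\xi_0 .$$
These vectors are mutually orthogonal, and
$$J\xi_0=\xi_1,\quad J\xi_1=-\xi_0,\quad J\xi_\perp=0,\qquad p\,\xi_0=\xi_0,\quad p\,\xi_1=0,\quad p\,\xi_\perp=\xi_\perp.\tag{5.2}$$
Put $\kappa_{\mathcal K}=\|\xi_0\|^2=\|\xi_1\|^2$. By Lemma 4.2, $\kappa_{\mathcal K}>0$ for $\mathcal K=\langle z\rangle'$.

We call a cell *good* if its state lies in the span of $\xi_0$ and $\xi_1$, and *bad* if its state is a multiple of $\xi_\perp$. A good cell is a qubit.

Below we consider operators on $w_0u^t$ of the form $H=\sum_{\mathbf c}E_{\mathbf c}\otimes H^{\mathbf c}$ with $H^{\mathbf c}\in\mathrm{End}(u)^{\otimes t}$. Here $\mathbf c$ runs over the tuples with $E_{\mathbf c}\ne0$. Such operators form an algebra, and $H\mapsto H^{\mathbf c}$ is a homomorphism.

**Proposition 5.4.** Let $\beta\in\{0,1\}^R$, and let $\Omega$ be a real skew-symmetric $2^t\times2^t$ matrix. There is $H\in\mathfrak L'(w_0u^t)$ of the above form, depending linearly on $\Omega$, such that the following holds for every complete $\mathbf c$.

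1. If $\beta$ is not the pattern of any $\mathcal K\in\mathbb K$, then $H^{\mathbf c}=0$.
2. If $\beta$ is the pattern of $\mathcal K\in\mathbb K$, then $H^{\mathbf c}$ acts as $\Omega$ on the vectors $\xi_{e_1}\otimes\dots\otimes\xi_{e_t}$ with $e\in\{0,1\}^t$. It annihilates every tensor product of $\xi_0,\xi_1,\xi_\perp$ containing a factor $\xi_\perp$.

*Proof.* A superscript $(i)$ indicates action on the $i$-th cell. Fix $i$ and a set $S$ of other cells, and put $Q_{\mathcal K}=\prod_{j\in S}(1-p_{\mathcal K}^{(j)})$. By Proposition 3.4 and linearity, the families
$$B_{\mathcal K}=\chi^\beta_{\mathcal K}\otimes p_{\mathcal K}^{(i)}Q_{\mathcal K},\qquad B'_{\mathcal K}=\chi^\beta_{\mathcal K}\otimes q_{\mathcal K}^{(i)}$$
are admissible. Lemma 5.3(2), applied with $S=\emptyset$, shows that
$$A=\sum_{\mathcal K}\chi^\beta_{\mathcal K}\otimes A_{\mathcal K}^{(i)}\ \in\mathfrak L'.$$
Using both parts of Lemma 5.3 we get, for all $n\ge0$,
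$$H_n=\sum_{\mathcal K}\gamma_{\mathcal K}\big[\mathrm{ad}_A^{2n}(B_{\mathcal K}),B'_{\mathcal K}\big]\ \in\mathfrak L'.$$

Let $\mathbf c$ be complete. In case 1 we have $H_n^{\mathbf c}=0$. In case 2 only the term $\mathcal K$ survives, and $A^{\mathbf c}=A_{\mathcal K}^{(i)}$. The anticommutation relations give
$$\mathrm{ad}_{A_{\mathcal K}}^{2n}(p_{\mathcal K})=\tfrac12(4A_{\mathcal K}^2)^n(2p_{\mathcal K}-1)\qquad(n\ge1),$$
and $A_{\mathcal K}^2$ commutes with $q_{\mathcal K}$. Hence $H_n^{\mathbf c}=4^n(A_{\mathcal K}^{(i)})^{2n+1}Q_{\mathcal K}$ for all $n\ge0$. A linear combination of the $H_n$, with coefficients depending only on $f_1$, therefore has $\mathbf c$-component
$$J_{\mathcal K}^{(i)}\prod_{j\in S}\big(1-p_{\mathcal K}^{(j)}\big).\tag{5.3}$$

By (5.2), $1-p$ acts as $|1\rangle\langle1|$ on a good cell and as zero on a bad cell. Likewise, $(1+\frac12\mathrm{ad}_J^2)(1-p)$ acts as $|0\rangle\langle0|$ on a good cell and as zero on a bad cell.

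Now take $S$ to be all cells other than $i$. Apply $1+\frac12\mathrm{ad}^2_{J^{(j)}}$ to (5.3) for any chosen set of cells $j\in S$, where $J^{(j)}$ is provided by (5.3) with no controls. This gives the infinitesimal rotation along any edge of the cube $\{0,1\}^t$, extended by zero to vectors with a bad cell. As the cube is connected, these rotations generate $\mathfrak{so}(2^t)$.

The Lie polynomials used do not depend on $\mathbf c$ or $\mathcal K$. Choosing one for each element of a basis of $\mathfrak{so}(2^t)$ proves the claim. ∎

Thus for each $\beta$, any gate in $SO(2^t)$ is available as $e^H$. For complete $\mathbf c$, it acts as that gate if $\beta$ is a pattern and all $t$ cells are good, and it acts as the identity otherwise. It can be applied to any $t$ cells of a longer word by conjugating with a braid that permutes the cells. By naturality, the conjugate acts on the chosen tensor factors.

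### 5.3 Sequence of reductions

#### First Step: a complete problem

Consider circuits $\mathsf U$ on $n\ge3$ qubits made of NOT, CNOT, Toffoli and Hadamard gates. These gates suffice for BQP [Sh, Ah].

Given a circuit for a problem in BQP, run it, flip an additional qubit if it rejects, and run it backwards. For the resulting circuit $\mathsf U$, the number
$$\alpha=\langle0^n|\mathsf U|0^n\rangle$$
is the acceptance probability. So for any fixed $\epsilon>0$ it is BQP-hard to decide whether $\alpha\in[1-\epsilon,1]$ or $\alpha\in[0,\epsilon]$. We will reduce this problem to $\mathrm{Amp}(\omega)$.

#### Second Step: one register

A *register* with label $\beta$ consists of four *work cells* and $n$ *blocks* of $r$ cells each. We use two kinds of gates from Proposition 5.4, both with label $\beta$:

- a gate of $\mathsf U$ on the first three work cells, tensored with the identity on the fourth ($t=4$);
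- the swap of one work cell with one cell of a block, tensored with the identity on the other three work cells ($t=5$).

All of these have determinant $1$. Each involves all four work cells, so they all act trivially if one work cell is bad.

Suppose that $\mathbf c$ is complete, that $\beta$ is a pattern, that all work cells are good, and that each block contains a good cell. We store the $j$-th qubit of the circuit in the first good cell of the $j$-th block. All other good cells are in the state $\xi_0$.

To *load* this qubit into a work cell, swap the work cell successively with the cells $r,r-1,\dots,1$ of the block. Swaps with bad cells do nothing, and neither do swaps of two copies of $\xi_0$. So this moves the qubit into the work cell, whatever the positions of the good cells. The same swaps in the opposite order put it back.

For each gate of $\mathsf U$, we load three qubits that include those it acts on, apply the gate, and put them back. This sequence of gates does not depend on which cells are good. Under the stated conditions, it returns to the initial state with amplitude $\alpha$.

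#### Third Step: many registers

Take one reference system and $N$ registers for each $\beta\in\{0,1\}^R$, and run the sequence of the second step in every register. Let $\Psi$ be the tensor product of $\Psi_0$ and one copy of $\xi$ for each cell. Let $\mathsf W$ be the product of all gates.

Decompose $\Psi$ according to $\mathbf c$. For complete $\mathbf c$, also expand $\xi=\xi_0+\xi_\perp$ in each register whose label is a pattern, using the corresponding $\mathcal K$. The gates preserve $\mathbf c$ and the set of good cells, and different choices of these give orthogonal subspaces. Hence $\Psi^\dagger\mathsf W\Psi$ is the expectation of a random amplitude of modulus at most $1$. Given $\mathbf c$, the cells of a register belonging to $\mathcal K$ are good independently, each with probability $\kappa_{\mathcal K}$.

For complete $\mathbf c$, call a register *active* if its label is a pattern and its work cells are good. An inactive register contributes a factor $1$ to the amplitude. An active register with a good cell in each block contributes a factor $\alpha$.

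Let $\kappa$ be the smallest non-zero $\kappa_{\mathcal K}$. Choose the constant $N$, and then $r=O(\log n)$, such that
$$(1-\kappa^4)^N\le\tfrac1{60},\qquad 2^RNn\,(1-\kappa)^r\le\tfrac1{60}.$$
For complete $\mathbf c$, the first number bounds the probability that no register is active, as one sees from the registers belonging to $\langle z\rangle'$. The second bounds the probability that some active register has a block without good cells. So, outside an event of probability at most $\frac1{20}$, the amplitude is $\alpha^j$ for some $1\le j\le2^RN$.

Fix $\epsilon\le\frac1{20}$ with $(1-\epsilon)^{2^RN}\ge\frac{19}{20}$. Then
$$\alpha\ge1-\epsilon\ \Longrightarrow\ |\Psi^\dagger\mathsf W\Psi|\ge0.85,\qquad\qquad \alpha\le\epsilon\ \Longrightarrow\ |\Psi^\dagger\mathsf W\Psi|\le0.1.\tag{5.4}$$

#### Final Step: approximation by braids

Up to the positions of the cells, only finitely many gates $e^H$ occur, and they do not depend on the input. For each of them write $H=\mathsf C_l(h)$ with $h\in[\mathfrak g(w),\mathfrak g(w)]$, where $w$ is a fixed word. The gates of the second step are involutions, so $\Omega$, and hence $h$, can be taken to be $\pi$ times an algebraic matrix.

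Let $K$ be the commutator subgroup of the identity component of $G(w)$. It is compact, connected and semisimple, and $\Gamma(w)\cap K$ is dense in it.

Finitely many elements of $\Gamma(w)\cap K$ already generate a dense subgroup. To see this, take a finitely generated subgroup whose closure has maximal dimension. The identity component of that closure is normal in $K$. The quotient is connected and semisimple and has a dense locally finite subgroup, so it is trivial by the Jordan–Schur theorem.

We now use the Solovay–Kitaev theorem [Ku, Thm. 2.4]. For a compact connected semisimple matrix group with a finite, algebraic, densely generating set, it computes a word within $\delta$ of a given element in time polynomial in $\log(1/\delta)$. For any integer $M\ge1$, it gives a pure braid $b_M$ with $\|b_M-e^{h/M}\|\le M^{-2}$. Then $\mathsf C_l(b_M)$ is a contraction which equals $e^{H/M}+O(M^{-2})$. Therefore
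$$\big\|\mathsf C_l(b_M)^M-e^H\big\|=O(M^{-1}).$$

Suppose that $\mathsf W$ consists of $L$ gates. Replace each of them by the corresponding $\mathsf C_l(b_M)^M$, where $M$ is a sufficiently large constant multiple of $L$. This changes $\mathsf W$ by at most $0.1$ in norm. By (3.4), the new operator is $\mathsf C_{l'}(b')$ for a single pure braid $b'$, in which each copy of $b_M$ has its own auxiliary pairs.

Finally, $\Psi\otimes\eta^{\otimes l'}=b_0\,\eta^{\otimes n'}$ for an explicit braid $b_0$. The braid $b=b_0^{-1}b'b_0$ is pure, it is computable from $\mathsf U$ in polynomial time, and
$$\big|\mathsf A_\omega(b)-\Psi^\dagger\mathsf W\Psi\big|\le0.1 .$$
By (5.4), $|\mathsf A_\omega(b)|\ge\frac23$ if $\alpha\ge1-\epsilon$, and $|\mathsf A_\omega(b)|\le\frac13$ if $\alpha\le\epsilon$. Together with Lemma 2.1, this proves Theorem 5.1. ∎

## A Finite images and weak integrality

The following lemma was used in Proposition 4.1. It is one implication of the property F conjecture for unitary categories. We need it only as an ingredient and include a direct proof. For related results that pass from braid representations to the category, see [Ga].

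**Lemma A.1.** Let $\mathcal N$ be a unitary braided fusion category such that $\Gamma(y_1\cdots y_n)$ is finite for all $n$ and all simple $y_j$. Then $\mathcal N$ is weakly integral.

*Proof.* The hypothesis extends to arbitrary objects $y_j$ and passes to the category $\mathcal N_0$ of (F4). So we may assume that $\mathcal N$ is reduced.

We first claim that for simple $x$, every Galois conjugate of $d_x^2$ is real and at least $1$.

Let $Y$ be the sum of all simple objects and consider $w=xx^*x\,Y^M$. Let $\mu_j\in\Gamma(w)$ be the braid in which the $j$-th strand $Y$ passes over the intermediate strands, encircles the first two strands, and returns the same way. Let $P_1$ be the projection onto the common fixed space of $\mu_1,\dots,\mu_M$. Let $E_c$ project the first two strands onto their $c$-isotypic part. Each $E_c$ commutes with all $\mu_j$, and the Jones projection $e_1=E_{\mathbb 1}$ satisfies $e_1\le P_1$.

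Let $c\ne\mathbb 1$ be a summand of $xx^*$. It is not transparent, so $s=s(c,Y)\ne1$. Closing the $j$-th strand $Y$ shows that
$$\tau\big((\mu_i-s)^\dagger(\mu_j-s)E_c\big)=0\qquad\text{for }i<j.$$
So the average $\bar\mu=\frac1M\sum_j\mu_j$ satisfies $\tau\big((\bar\mu-s)^\dagger(\bar\mu-s)E_c\big)\le1/M$. Since $\bar\mu P_1=P_1$, this gives $|1-s|^2\,\tau(P_1E_c)\le1/M$. Summing over $c$, we find that $\tau(P_1-e_1)\to0$ as $M\to\infty$. Define $P_2\ge e_2$ in the same way for the second and third strands.

Choose $M$ with $\tau(P_i-e_i)<\frac13d_x^{-2}$ for $i=1,2$. We have
$$P_1P_2P_1-e_1e_2e_1=(P_1-e_1)P_2P_1+e_1(P_2-e_2)P_1+e_1e_2(P_1-e_1).$$
The support projection of this operator thus has trace less than $d_x^{-2}=\tau(e_1)$. So its kernel meets the range of $e_1$. Since $e_1e_2e_1=d_x^{-2}e_1$, the number $d_x^{-2}$ is an eigenvalue of $P_1P_2P_1$.

On the other hand, $P_1$ and $P_2$ are the images of the averaging idempotents $\varepsilon_1,\varepsilon_2\in\mathbb Q[\Gamma(w)]$ of two subgroups of the finite group $\Gamma(w)$. In the regular representation, $\varepsilon_1\varepsilon_2\varepsilon_1$ is a rational symmetric matrix with spectrum in $[0,1]$. Hence all conjugates of $d_x^{-2}$ lie in $(0,1]$, which proves the claim.

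Now put $S_{xy}=d_xd_y\,s(x,y)$ and $\Delta=\dim\mathcal N$. Each $h_y:x\mapsto S_{xy}/d_y$ is a character of the Grothendieck ring. Moreover, $\sum_yd_yS_{xy}$ equals $d_x\Delta$ if $x$ is transparent and $0$ otherwise [Mü2, Sec. 2].

Let $\sigma$ be a Galois automorphism, and consider the character $\chi(x)=\sigma(d_x)$. If $\chi$ differed from every $h_y$, orthogonality of characters would give
$$0=\sum_yd_y^2\sum_x\chi(x)h_y(x^*)=\Delta\sum_{x\text{ transparent}}\chi(x)\,d_x .$$
The right-hand side is positive, because transparent objects have integer dimension. So $\chi=h_y$ for some simple $y$. As $\mathbb 1$ is the only transparent summand of $yy^*$,
$$\sigma(\Delta)=\sum_xh_y(x)h_y(x^*)=d_y^{-2}\sum_cN_{yy^*}^{\,c}\sum_xd_xS_{xc}=\Delta/d_y^2 .$$
Thus $d_y^2=\Delta/\sigma(\Delta)$ has norm $1$. By the claim all its conjugates are at least $1$, so it equals $1$. Hence $\Delta$ is fixed by every $\sigma$, and being an algebraic integer it lies in $\mathbb Z$. ∎
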